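# The Dispersion of Lossy Source Coding for Markov and Other Stationary Mixing Sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the second-order asymptotics of lossy block coding for stationary $\beta$-mixing sources with Polish alphabets and bounded distortion. Suppose that $\beta(k)=O(k^{-r})$ for some $r>1$ and that the rate-distortion function $R$ is positive and differentiable at $D$. Then the smallest $n$-block codebook that exceeds distortion $D$ with probability at most $\epsilon$ has log-size $nR(D)+\sqrt{nV(D)}\,\Phi^{-1}(1-\epsilon)+o(\sqrt n)$. Here $V(D)$ is the variance rate of the $n$th-order tilted information, which is shown to exist. For finite-state irreducible aperiodic Markov and hidden Markov sources we prove that differentiability always holds, so the expansion is valid at every nontrivial distortion level. Under exponential mixing, the remainder is polylogarithmic for almost every $D$. For finite-alphabet hidden Markov sources, a single variable-rate code is second-order optimal without knowledge of the source.

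## I. Introduction

The rate-distortion function describes lossy compression in the limit of long blocks. For memoryless sources, the approach to this limit is also well understood. Let $M^*(n,D,\epsilon)$ be the least number of codewords needed to reproduce $n$ source letters within distortion $D$, except with probability $\epsilon$. Ingber and Kochman [2] and Kostina and Verdú [3] proved that
$$
\log M^*(n,D,\epsilon)=nR(D)+\sqrt{nV(D)}\,\Phi^{-1}(1-\epsilon)+o(\sqrt n), \tag{1}
$$
in fact with remainder $O(\log n)$. Here $\Phi$ is the standard normal distribution function, and $V(D)$ is called the *dispersion*. The same variance governs the codeword lengths of optimal variable-rate codes, as Kontoyiannis [4] had shown earlier; see [5], [6] for their expected redundancy. In lossless coding, the counterpart of (1) is known for Markov sources too [7].

When memory and distortion are both present, much less is known. The proofs of (1) rest on the product form of the optimal reproduction distribution, which makes the ideal codeword length a sum of independent terms. For a Markov source this distribution is unknown. Even for the binary symmetric chain with Hamming distortion, a formula for $R(D)$ is available only below Gray's critical distortion [8], [9].

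Earlier second-order results avoid this difficulty in one of three ways. Gaussian sources under squared error can be transformed into independent components (Tian and Kostina [10], Tasci and Kostina [11]). At low distortion, the Shannon lower bound relates the problem to the lossless one (Kostina [12]). Finally, one can insist on memoryless random codebooks (see Dembo and Kontoyiannis [13]), but these generally miss $R(D)$. For arbitrary sources, [3], [4] and [14] give bounds in terms of $n$th-order optimal distributions, without a limit theorem for those quantities. To our knowledge, the following questions have remained open even for two-state chains:

1. Does (1) hold for Markov sources at all distortion levels, and with what $V(D)$?
2. If so, how large is the remainder, and must the code know the source?

We start from a method of Raginsky [1], developed for joint universal coding and identification. It replaces a $\beta$-mixing source by independent blocks, controls a change of source through a *Lagrangian mismatch* bound, and describes a choice by its waiting time in a random database. The mismatch bound in [1] compares optimal *expected* Lagrangians and needs no knowledge of the optimal codes. We prove a version that compares the optimal Lagrangian costs of *individual realizations*. Applied to a block and its decoupled halves, it shows that the optimal cost is additive up to an error whose tails do not depend on the block length. This is enough for a central limit theorem.

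We answer the first question affirmatively, for hidden Markov sources as well. For the second, we obtain a polylogarithmic remainder at almost every distortion level, and a universal code.

Section II fixes notation, and Section III states the results. Sections IV and V contain the proofs. Examples follow in Section VI and open questions in Section VII. The Appendix establishes the basic inequalities for Lagrange-optimal reproduction distributions.

## II. Preliminaries

Logarithms are natural. For a random variable $U$ we write $\overline U=U-\mathbb EU$ and $\|U\|_p=(\mathbb E|U|^p)^{1/p}$.

### A. Sources

A source is a stationary process $\{X_i\}_{i\in\mathbb Z}$ with a Polish alphabet $\mathcal X$. Its mixing coefficient $\beta(k)$ is the largest difference, over measurable sets, between the joint law of $(X_{-\infty}^0,X_k^\infty)$ and the product of the two marginals. It is unchanged by time reversal. We use the maximal coupling theorem.

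**Lemma 2.1** (Goldstein [18], Berbee [19]). *On an enlarged probability space there is a copy $\widetilde X_1^\infty$ of $X_1^\infty$, independent of $X_{-\infty}^0$, such that $\mathbb P(\widetilde X_k^\infty\ne X_k^\infty)\le\beta(k)$ for all $k\ge1$.*

Thus, if a block $X=X_1^n$ is cut into consecutive parts $(X',X'')$, there is a copy $\widetilde X''$ of $X''$, independent of $X'$, whose Hamming distance $\tau$ from $X''$ satisfies
$$
\mathbb P(\tau\ge k)\le\beta(k),\qquad k\ge1. \tag{2}
$$
The same holds with the two parts interchanged.

A *hidden Markov source* is the output of a memoryless channel whose input is a stationary, irreducible, aperiodic, finite-state Markov chain. This includes the chain itself. For such sources $\beta(k)$ decays exponentially.

### B. Codes

Let $\mathcal Y$ be a Polish reproduction alphabet and $\rho:\mathcal X\times\mathcal Y\to[0,1]$ a Borel distortion function. For blocks, put
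$$
\rho(x,y)=\sum_{i=1}^n\rho(x_i,y_i),\qquad B(x)=\{y\in\mathcal Y^n:\rho(x,y)\le nD\}.
$$
The *excess probability* of a codebook in $\mathcal Y^n$ is the probability that it does not meet $B(X_1^n)$. So $M^*(n,D,\epsilon)$ is the least size of a codebook with excess probability at most $\epsilon$.

The rate-distortion function
$$
R(D)=\inf_n\frac1n\inf\{I(X_1^n;Y_1^n):\mathbb E\rho(X_1^n,Y_1^n)\le nD\}
$$
is convex and nonincreasing. Let $D_0=\inf\{D:R(D)<\infty\}$. We call $D$ *nontrivial* if $D>D_0$ and $R(D)>0$. In that case all subgradients of $R$ at $D$ are negative, and $D<D_{\max}:=\inf_y\mathbb E\rho(X_1,y)$.

### C. Lagrangians and tilted information

For a *slope* $\mu>0$ and a probability measure $Q$ on $\mathcal Y^n$, define
$$
Z_Q^\mu(x)=\int e^{-\mu\rho(x,y)}Q(dy),\qquad F_n(\mu)=\inf_Q\mathbb E[-\log Z_Q^\mu(X_1^n)].
$$
It is classical [15] that $F_n(\mu)$ is the infimum of $I(X_1^n;Y_1^n)+\mu\mathbb E\rho(X_1^n,Y_1^n)$ over all test channels. Since $F_n$ is subadditive,
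$$
L(\mu):=\inf_D\{R(D)+\mu D\}=\inf_n\frac{F_n(\mu)}n=\lim_n\frac{F_n(\mu)}n .
$$

By Lemma A.1, for each $n$ and $\mu$ we can fix $Q_n^\mu$ so that $j_n^\mu=-\log Z^\mu_{Q_n^\mu}$ satisfies
$$
\mathbb E\exp\{j_n^\mu(X_1^n)-\mu\rho(X_1^n,y)\}\le2\qquad\text{for all }y\in\mathcal Y^n. \tag{3}
$$
Write $J_n^\mu=j_n^\mu(X_1^n)$ and $j_0^\mu=0$. Any minimizer in $F_n(\mu)$ satisfies (3), and then $J_n^\mu$ is the tilted information of [3] up to an additive constant. The associated test channel is
$$
W_n^\mu(dy|x)=e^{j_n^\mu(x)-\mu\rho(x,y)}Q_n^\mu(dy).
$$
Clearly $0\le j_n^\mu\le\mu n$, and changing one letter of $x$ changes $j_n^\mu(x)$ by at most $\mu$. Lemma A.2 gives, for all $Q$, all slopes $\mu,\nu$ and all $\theta\in[0,1]$,
$$
\mathbb E\big[e^{J_n^\mu}Z_Q^\mu(X_1^n)\big]\le2,\qquad F_n(\mu)\le\mathbb EJ_n^\mu\le F_n(\mu)+\log2, \tag{4}
$$
$$
\mathbb E\exp\{J_n^\mu-J_n^\nu\}\le2e^{n|\mu-\nu|}, \tag{5}
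$$
$$
\mathbb E\exp\big\{\theta J_n^\mu+(1-\theta)J_n^\nu-J_n^{\theta\mu+(1-\theta)\nu}\big\}\le2. \tag{6}
$$

## III. Statement of Results

We use two mixing conditions.

*Condition 1.* $\beta(k)=O(k^{-r})$ for some $r>1$.

This is the range of exponents for which the coefficients are summable, as in the classical central limit theorem for bounded mixing sequences.

*Condition 2.* $\beta(k)=O(e^{-ck})$ for some $c>0$.

Neither condition involves the optimal reproduction distributions, which need not even exist.

**Theorem 3.1.** *Assume Condition 1. For every $\lambda>0$ the limit*
$$
V_\lambda=\lim_{n\to\infty}n^{-1}\operatorname{Var}J_n^\lambda
$$
*exists, is finite, and does not depend on the choice of the $Q_n^\lambda$. If $D$ is nontrivial and $R$ is differentiable at $D$, then (1) holds for every $\epsilon\in(0,1)$, with $V(D)=V_\lambda$ and $\lambda=-R'(D)$.*

By convexity, the differentiability requirement excludes at most countably many levels. For hidden Markov sources it excludes none.

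**Theorem 3.2.** *The rate-distortion function of a hidden Markov source is differentiable at every nontrivial $D$. Hence (1) holds at every such $D$.*

**Theorem 3.3.** *Assume Condition 2. For Lebesgue-almost every nontrivial $D$ and every $\epsilon\in(0,1)$,*
$$
\log M^*(n,D,\epsilon)=nR(D)+\sqrt{nV(D)}\,\Phi^{-1}(1-\epsilon)+O(\log^{10}n).
$$

Like $R(D)$ itself, the dispersion is given by a limit. The proof shows that under Condition 2,
$$
\sqrt{V_\lambda}=\sqrt{m^{-1}\operatorname{Var}J_m^\lambda}+O(m^{-1/2}).
$$
For finite alphabets, $J_m^\lambda$ is obtained from a finite convex program.

A prefix code is *$D$-semifaithful* if it reproduces every $x$ by a point of $B(x)$. We measure codeword lengths in nats.

**Corollary 3.4.** *Let the alphabets be finite, let $\min_y\rho(x,y)=0$ for all $x$, and let $D>0$. There are $D$-semifaithful codes, depending only on $\rho$ and $D$, whose lengths $\mathsf l_n=\mathsf l_n(X_1^n)$ have the following properties for every hidden Markov source with $R(D)>0$.*

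1. *$(\mathsf l_n-nR(D))/\sqrt n$ converges in law to $N(0,V(D))$.*
2. *For any other $D$-semifaithful codes, with lengths $\mathsf l_n'$, we have $(\mathsf l_n-\mathsf l_n')_+/\sqrt n\to0$ in probability.*

*Moreover, for each such source, $\mathbb E\,\mathsf l_n=nR(D)+O(\log^{10}n)$ at almost every nontrivial $D$.*

## IV. Proof of Theorem 3.1

### A. The main idea

The natural candidate for the ideal codeword length is $H^\lambda$, where
$$
H^\mu=J_n^\mu-\mu nD .
$$
We first show that $J_n^\mu$ is almost additive (Section IV-B), and hence asymptotically normal (Section IV-C).

We must then convert the Lagrangian penalty into the hard constraint $\rho\le nD$. In the memoryless case this is done with a local limit estimate, which is not available here. Instead, we find two neighboring slopes whose reproductions have distortions on opposite sides of $nD$. We join a prefix of one to a suffix of the other (Sections IV-D and IV-E).

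Fix $\lambda>0$. All slopes lie in $(0,2\lambda]$, and $\ell=\log n$. The letter $C$ denotes constants that may depend on the source, $\lambda$ and $D$, but not on block lengths or on the slopes. Under Condition 1 we may assume $r<2$, and we put $\gamma=(r-1)/2$. Under Condition 2 we put $\gamma=1/2$.

### B. Pointwise Lagrangian mismatch

Cut $X=X_1^n$ into $(X',X'')$, of lengths $a$ and $b$, and take $\widetilde X''$ and $\tau$ as in (2). This coupling does not depend on the slope. Omitting the superscript $\mu$, define
$$
\xi=j_n(X)-j_a(X')-j_b(X''),\qquad \zeta=j_n(X)-j_a(X')-j_b(\widetilde X'').
$$

**Lemma 4.1.** *There is a random variable $\omega\ge\max(\xi,0)$ with $\mathbb Ee^\omega\le7$ such that*
$$
\max(|\xi|,|\zeta|)\le\omega+2\mu\tau .
$$

*Proof.* Inequality (4) with $Q=Q_a^\mu\times Q_b^\mu$ gives $\mathbb Ee^\xi\le2$. For the other direction, put $\widetilde X=(X',\widetilde X'')$ and
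$$
\widetilde\xi=j_a(X')+j_b(\widetilde X'')-j_n(\widetilde X).
$$
By independence and (3),
$$
\mathbb Ee^{\widetilde\xi}=\int\mathbb E\big[e^{j_a(X')-\mu\rho(X',y')}\big]\,\mathbb E\big[e^{j_b(\widetilde X'')-\mu\rho(\widetilde X'',y'')}\big]\,Q_n^\mu(dy',dy'')\le4 .
$$
The Lipschitz property of $j_n$ and $j_b$ gives $|\zeta-\xi|\le\mu\tau$ and $|\zeta+\widetilde\xi|\le\mu\tau$. Take $\omega=\max(0,\xi,\widetilde\xi)$. ∎

Since $\tau\le n$, it follows from (2) that
$$
\mathbb E|\zeta|\le C,\qquad \|\zeta\|_2^2\le C+C\sum_{k\le n}k\beta(k)\le Cn^{1-2\gamma}. \tag{7}
$$
Under Condition 2 we also have $\|\zeta\|_p\le Cp$ for all $p\ge2$.

### C. The central limit theorem

A *combination* is a sequence $U_n=\sum_{i=1}^3c_iJ_n^{\mu_i}$ with $|c_i|\le2$. Because the coupling is common to all slopes, the moment bounds above also hold for the cutting error of a combination. Part (a) of the next lemma is analogous to the Wyner–Ziv bound [17]. The halving argument is familiar from the contraction method [20].

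**Lemma 4.2.** *Let $U$ be a combination.*

*(a) $|\mathbb EJ_n^\mu-nL(\mu)|\le C$.*

*(b) Let $n=n_1+\dots+n_q$ with all $n_i\le m$, and let $\Sigma$ be a sum of independent variables distributed as $\overline U_{n_1},\dots,\overline U_{n_q}$. There is a coupling with*
$$
\|\overline U_n-\Sigma\|_2\le C\sqrt q\,m^{1/2-\gamma}.
$$
*Under Condition 2, for each $p\ge2$ there is a coupling with $\|\overline U_n-\Sigma\|_p\le Cp^{3/2}\sqrt q$.*

*(c) For some $v\ge0$, $\overline U_n/\sqrt n$ converges in law to $N(0,v)$, and $\big|\|\overline U_n\|_2-\sqrt{nv}\big|\le Cn^{1/2-\gamma}$.*

*(d) If $0<\delta=|\mu-\nu|\le1$, then $\|\overline{J_n^\mu}-\overline{J_n^\nu}\|_2\le C\sqrt n\,(\delta+1/n)^\gamma$.*

*Proof.* (a) By (7), $\mathbb EJ_n^\mu+C$ is subadditive and $\mathbb EJ_n^\mu-C$ is superadditive. By (4), $\mathbb EJ_n^\mu/n\to L(\mu)$. Apply Fekete's lemma to both sequences.

(b) Halve the list of $q$ blocks repeatedly. After $i$ rounds there are at most $2^i$ groups, each containing at most $\lceil q/2^i\rceil$ blocks. Let $\Sigma_i$ be the sum of independent copies of $\overline U$ at the lengths of these groups. Couple $\Sigma_i$ with $\Sigma_{i+1}$ by applying Lemma 4.1 independently in each group that is split.

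Independent centered variables satisfy
$$
\Big\|\sum_s\eta_s\Big\|_p\le C\sqrt p\,\Big(\sum_s\|\eta_s\|_p^2\Big)^{1/2}. \tag{8}
$$
So the $L^2$ Wasserstein distance between $\Sigma_i$ and $\Sigma_{i+1}$ is at most $C2^{i/2}(mq/2^i)^{1/2-\gamma}$. Under Condition 2, their $L^p$ Wasserstein distance is at most $Cp^{3/2}2^{i/2}$. Sum these bounds over the $i$ with $2^i<q$.

(c) Fix $m$, put $s_m=\|\overline U_m\|_2/\sqrt m$, and use blocks of length $m$ together with at most one shorter block. As $n\to\infty$, $\Sigma/\sqrt n$ tends to $N(0,s_m^2)$ in law and in second moment, hence in $L^2$ Wasserstein distance. By (b), the upper limit of the distance from $\overline U_n/\sqrt n$ to $N(0,s_m^2)$ is at most $Cm^{-\gamma}$. Therefore $|s_m-s_{m'}|\le C(m^{-\gamma}+m'^{-\gamma})$. Both claims follow with $\sqrt v=\lim s_m$.

(d) Take $U=J^\mu-J^\nu$ and $m=\min\{n,\lfloor1/\delta\rfloor\}$. By (5), used in both directions, $\|U_{m'}\|_2\le C$ for $m'\le m$. Part (b) with $q=\lceil n/m\rceil$ gives $\|\overline U_n\|_2\le C\sqrt n\,m^{-\gamma}$. ∎

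In particular, $V_\lambda$ exists. By (4), two admissible choices of $J_n^\lambda$ differ by a variable that is bounded in $L^2$, so $V_\lambda$ does not depend on the choice.

### D. Restricting the test channel to part of a block

In the setting of Lemma 4.1, draw $Y=(Y',Y'')$ from $W_n^\mu(\cdot|X)$, conditionally independently of the coupling. Let $Q',Q''$ be the two marginals of $Q_n^\mu$.

**Lemma 4.3.** *Let $g\ge1$ be an integer and $\mathcal E=\{\tau<g,\ \omega\le g\}$. For every measurable $f\ge0$,*
$$
\mathbb E[1_{\mathcal E}f(X',Y')]\le e^{Cg}\,\mathbb E\int f(X',y')\,e^{j_a(X')-\mu\rho(X',y')}Q'(dy').
$$
*The same holds for the second part, with the coupling that keeps $X''$ and replaces $X'$.*

*Proof.* On $\mathcal E$, the density of $W_n^\mu(\cdot|X)$ with respect to $Q_n^\mu$ is at most
$$
e^{g+2\mu g}\;e^{j_a(X')-\mu\rho(X',y')}\;e^{j_b(\widetilde X'')-\mu\rho(\widetilde X'',y'')}.
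$$
Insert this bound and drop the indicator. For fixed $y$, the last factor is independent of $X'$, and its mean is at most $2$ by (3). The second part is symmetric. ∎

### E. Construction of the codebook distribution

From now on $R$ is differentiable at the nontrivial level $D$, and $\lambda=-R'(D)$. Put
$$
\kappa(\mu)=R(D)+\mu D-L(\mu).
$$
This function is nonnegative, and it vanishes exactly when $-\mu$ is a subgradient of $R$ at $D$. Hence $\kappa(\mu)>0$ for $\mu\ne\lambda$. By Lemma 4.2(a),
$$
\mathbb EH^\mu=nR(D)-n\kappa(\mu)+O(1). \tag{9}
$$
Fix an integer $k_0\ge1$ with $2^{-k_0}\le\lambda/2$. Let $k_n=\lceil\log_2n\rceil$ and
$$
\Gamma_n=\max_{k_0\le k\le k_n}\ \max_\pm\ \big(H^{\lambda\pm2^{-k}}-H^\lambda\big)_+ .
$$

**Lemma 4.4.** *Let $g=g_n$ be integers with $10\ell\le g=o(n)$. There are probability measures $Q_n$ on $\mathcal Y^n$ such that*
$$
-\log Q_n(B(X))\le H^\lambda+2\Gamma_n+Cg
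$$
*except with probability $O(n^{-1}+n\beta(g)/g)$. Only the constant in $O(\cdot)$ depends on $k_0$.*

*Proof.* Let $\mathcal G$ be the grid of spacing $2^{-k_n}$ from $\lambda-2^{-k_0}$ to $\lambda+2^{-k_0}$. It has $O(n)$ points. As cut positions use $n$ and the multiples of $g$ in $[0,n)$; for a cut with an empty part, take $\tau=\omega=0$. For each $\mu\in\mathcal G$, draw $Y^\mu$ from $W_n^\mu(\cdot|X)$. We show that four statements hold outside an event of the stated probability.

*(i) For all cuts and slopes, both couplings have $\tau<g$ and $\omega\le g$, so that $|\xi|\le Cg$. For neighboring slopes, $|j_a^\mu(X')-j_a^\nu(X')|\le g+1$.*

There are $O(n/g)$ couplings, and (2) applies to each. Each of the other $O(n^2)$ requirements fails with probability $O(e^{-g})$, by Lemma 4.1 or by (5).

*(ii) For all cuts and slopes, writing $Y^\mu=(Y',Y'')$,*
$$
-\log Q'\{z:\rho(X',z)\le\rho(X',Y')\}\le j_a^\mu(X')-\mu\rho(X',Y')+C_1g, \tag{10}
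$$
*and likewise for the second part.*

Let $f$ be the indicator that (10) fails. Fix $x'$ and put $\pi(y')=Q'\{z:\rho(x',z)\le\rho(x',y')\}$. Then $Q'\{\pi\le u\}\le u$ for every $u$. On the set where $s\le\rho(x',y')<s+1$, failure implies
$$
\pi(y')\le\exp\{-j_a^\mu(x')+\mu(s+1)-C_1g\}.
$$
That set therefore contributes at most $e^{\mu-C_1g}$ to the inner integral in Lemma 4.3. Sum over $s=0,\dots,n$. For $C_1$ large enough, failure on $\mathcal E$ has probability at most $e^{-g}$.

*(iii) $\max_{\mu\in\mathcal G}H^\mu\le H^\lambda+2\Gamma_n+2g$.*

For $\mu\ne\lambda$, some $\nu=\lambda\pm2^{-k}$ with $k_0\le k\le k_n$ has the form $\theta\mu+(1-\theta)\lambda$ with $\theta\in[1/2,1]$. By (6), $\theta(H^\mu-H^\lambda)\le H^\nu-H^\lambda+g$ except with probability $2e^{-g}$.

*(iv) $\rho(X,Y^\mu)>nD$ at the smallest slope of $\mathcal G$, and $\rho(X,Y^\mu)<nD$ at the largest.*

By the definition of $W_n^\mu$ and (4),
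$$
\mathbb E\exp\{J_n^\lambda-J_n^\mu+(\mu-\lambda)\rho(X,Y^\mu)\}=\mathbb E\big[e^{J_n^\lambda}Z^\lambda_{Q_n^\mu}(X)\big]\le2 .
$$
So, except with probability $2e^{-g}$,
$$
(\mu-\lambda)\big(\rho(X,Y^\mu)-nD\big)\le H^\mu-H^\lambda+g .
$$
At either endpoint, the right side has mean $-n\kappa(\mu)+o(n)$ and variance $O(n)$. It is therefore negative with probability $1-O(1/n)$.

Now assume (i)–(iv). There are neighboring slopes $\mu<\nu$ with $\rho(X,Y^\mu)>nD\ge\rho(X,Y^\nu)$. Form a word from the first $a$ letters of $Y^\nu$ and the remaining letters of $Y^\mu$. Its distortion changes by at most $g$ from one cut position to the next. So for some $a$, the distortions $d',d''$ of its two parts satisfy
$$
nD-g<d'+d''\le nD .
$$
Let $Q_{\mu,a}$ be the product of the first marginal of $Q_n^\nu$ and the second marginal of $Q_n^\mu$. By (ii) and then (i),
$$
-\log Q_{\mu,a}(B(X))\le j_a^\nu(X')-\nu d'+j_b^\mu(X'')-\mu d''+2C_1g\le H^\mu+Cg .
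$$
Let $Q_n$ be the average of all $O(n^2)$ measures $Q_{\mu,a}$. Averaging costs $O(\ell)$, and (iii) completes the proof. ∎

### F. Performance of the code

We use two standard bounds [3]. First, summing (3) over the codewords of a codebook of size $M$ shows that
$$
\mathbb P\big(\text{the codebook meets }B(X),\ H^\lambda\ge\log M+\ell\big)\le2/n .
$$
Its excess probability is therefore at least
$$
\mathbb P(H^\lambda\ge\log M+\ell)-2/n. \tag{11}
$$
Second, drawing $M$ codewords independently from $Q_n$ shows that some codebook has excess probability at most
$$
\mathbb P\big(-\log Q_n(B(X))>\log M-\ell\big)+e^{-n}. \tag{12}
$$

By (9) and Lemma 4.2(c), $(H^\lambda-nR(D))/\sqrt n$ converges in law to $N(0,V_\lambda)$. With (11), this gives the lower bound in (1).

For the upper bound, take $g=\lceil n^\vartheta\rceil$ with $1/(1+r)<\vartheta<1/2$. Then $g=o(\sqrt n)$ and $n\beta(g)/g\to0$. By (9) and Lemma 4.2(d),
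$$
\frac{\mathbb E\Gamma_n}{\sqrt n}\le C\sum_{k=k_0}^{k_n}(2^{-k}+1/n)^\gamma\le C2^{-\gamma k_0}+o(1). \tag{13}
$$
Let $z\in\mathbb R$, $\eta>0$ and $M=\lceil\exp\{nR(D)+(z+2\eta)\sqrt n\}\rceil$. By Lemma 4.4 and Markov's inequality, the upper limit of (12) is at most
$$
\mathbb P(N(0,V_\lambda)\ge z)+C2^{-\gamma k_0}/\eta .
$$
If $z>\sqrt{V_\lambda}\,\Phi^{-1}(1-\epsilon)$, this is less than $\epsilon$ for large $k_0$. Since $\eta$ and such $z$ are arbitrary, (1) follows, including the case $V_\lambda=0$. ∎

## V. Proofs of the Remaining Results

Condition 2 holds throughout this section. For slopes $\mu-\delta,\mu,\mu+\delta$, define the second differences
$$
K_m=2J_m^\mu-J_m^{\mu-\delta}-J_m^{\mu+\delta},\qquad s=2L(\mu)-L(\mu-\delta)-L(\mu+\delta)\ge0 .
$$
By Lemma 4.2(a) and (6),
$$
\mathbb EK_m=ms+O(1),\qquad \mathbb Ee^{-K_m/2}\le2,\qquad \mathbb E|K_m|\le ms+C. \tag{14}
$$

### A. Differentiability: proof of Theorem 3.2

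We show that a corner of $R$ would make a weighted distortion almost a function of the source alone. Resampling a short stretch of the source then gives a contradiction. The use of slowly varying weights is borrowed from rigidity arguments for point processes [21].

Suppose that $R$ is not differentiable at a nontrivial $D$. Then $L(\mu)=R(D)+\mu D$ on some interval $[\lambda-\delta,\lambda+\delta]$ with $0<\delta<\lambda$. Constants may now depend on $\delta$. Let $n=2^k$, draw $Y$ from $W_n^\lambda(\cdot|X)$, and put $A_a=\sum_{i\le a}\rho(X_i,Y_i)$.

*Step 1: bounded conditional fluctuations.* For the second difference centered at $\lambda$ we have $s=0$, so $K_a$ is bounded in $L^1$ by (14). Its limiting variance in Lemma 4.2(c) must then be zero. Since $\gamma=1/2$, the same lemma gives $\|K_a\|_2\le C$.

For $\mu=\lambda\pm\delta$, apply Lemma 4.3 at slope $\lambda$ to
$$
f_\pm(x',y')=\exp\{j_a^\mu(x')-j_a^\lambda(x')-(\mu-\lambda)\rho(x',y')\}.
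$$
By (4), $\mathbb E[1_{\mathcal E}f_\pm]\le2e^{Cg}$. Hence
$$
\mathbb P\big(\log f_\pm>(C+1)g\big)\le\beta(g)+9e^{-g}\qquad\text{for all }g,
$$
and so $\|(\log f_\pm)_+\|_2\le C$. With $\Delta_a=J_a^{\lambda+\delta}-J_a^\lambda$ we have the identities
$$
\delta A_a-\Delta_a=-\log f_+=K_a+\log f_- .
$$
They give $\|\delta A_a-\Delta_a\|_2\le C$. Now $\Delta_a$ is a function of $X$, and its mean is $a\delta D+O(1)$. Therefore $G_a=A_a-\mathbb E[A_a|X]$ satisfies
$$
\|G_a\|_2\le C,\qquad |\mathbb EA_a-aD|\le C,\qquad 0\le a\le n. \tag{15}
$$

*Step 2: a weighted sum with vanishing conditional variance.* For a dyadic interval $I\subseteq\{1,\dots,n\}$, let $G_I$ be the average of $G_a$ over $a\in I$. Orthogonality of the Haar expansion gives
$$
\sum_{i=0}^{k-1}\ \operatorname*{average}_{I,I'\text{ siblings of length }2^i}\ \tfrac14\|G_{I'}-G_I\|_2^2\le\frac1n\sum_{a=1}^n\|G_a\|_2^2\le C .
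$$
So some siblings $I<I'$, of length $m\ge\sqrt n$, satisfy $\|G_{I'}-G_I\|_2\le C/\sqrt k$. Let $c$ be the first point of $I'$, and define
$$
\Psi(x,y)=\sum_i\Big(1-\frac{|i-c|}m\Big)_+\rho(x_i,y_i),\qquad \psi(x)=\int\Psi(x,y)W_n^\lambda(dy|x).
$$
Then $G_{I'}-G_I=\Psi(X,Y)-\psi(X)$.

*Step 3: resampling.* Fix a large integer $h$, and let $n$ be so large that $m>h$. Given the hidden states outside $[c-h,c+h]$, draw new states and outputs inside this window, independently of everything else. The resulting block $X^*$ has the law of $X$.

The two blocks differ in at most $2h+1$ letters, so $W_n^\lambda(\cdot|X)\le e^{2\lambda(2h+1)}W_n^\lambda(\cdot|X^*)$. Thus the law of $(X^*,Y)$ is at most $e^{2\lambda(2h+1)}$ times the law of $(X,Y)$. Since $\mathbb E\psi(X^*)=\mathbb E\Psi(X,Y)$,
$$
|\mathbb E\Psi(X^*,Y)-\mathbb E\Psi(X,Y)|\le\mathbb E|\Psi(X^*,Y)-\psi(X^*)|\le\frac{Ce^{2\lambda(2h+1)}}{\sqrt k}. \tag{16}
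$$

We now bound the same difference from below. Let $P$ be the hidden transition matrix, and condition on $Y$ and on the states $u,v$ at the times $c\mp(h+1)$. A new state at distances $t,t'$ from these times equals $w$ with probability
$$
P^t(u,w)P^{t'}(w,v)/P^{2h+2}(u,v).
$$
For large $h$, this differs from the stationary probability of $w$ by at most $Ce^{-\min(t,t')/C}$. Hence
$$
\sum_{|i-c|\le h}\mathbb E\rho(X_i^*,Y_i)\ge(2h+1)D_{\max}-C .
$$
Together with (15), this gives
$$
\mathbb E\Psi(X^*,Y)-\mathbb E\Psi(X,Y)\ge(2h+1)(D_{\max}-D)-C-(2h+1)h/m,
$$
where $C$ does not depend on $h$. Choose $h$ so that $(2h+1)(D_{\max}-D)>C+1$, and let $n\to\infty$. This contradicts (16). ∎

### B. The remainder: proof of Theorem 3.3

We need a sharper bound on $\Gamma_n$ and a rate in the central limit theorem. The first lemma uses a stopping argument of the kind introduced by Hoffmann-Jørgensen [22].

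**Lemma 5.1.** *Except with probability $O(n^{-2})$, we have $|\overline K_n|\le C\ell^{5/2}\sqrt{1+ns}$.*

*Proof.* Let $m=\min\{n,\lceil1/s\rceil\}$, with $m=n$ if $s=0$, and let $m'\le m$. By (14), $\mathbb E|K_{m'}|\le C$. Write $K(I)$ for the second difference evaluated on the source letters in an interval $I\subseteq[1,m']$.

Take $t=C_2\ell$ with $C_2$ large. By (14), Lemma 4.1 and a union bound, the following holds except with probability $n^{-10}$: for all intervals $I$ and all adjacent pairs $I,I'$,
$$
K(I)\ge-t,\qquad |K(I\cup I')-K(I)-K(I')|\le t. \tag{17}
$$
Call $I$ *heavy* if $K(I)\ge5t$. Under (17), the existence of a heavy interval forces $K_{m'}\ge t$. By Markov's inequality, a heavy interval therefore exists with probability at most $1/2$.

Scan from the left until a heavy interval is completed, skip $g=\lceil C_3\ell\rceil$ letters, and start again. Let $T_i$ be the time of the $i$th completion. Summing over the values of $T_i$ and using mixing, we obtain
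$$
\mathbb P(T_{i+1}\le m')\le\tfrac12\mathbb P(T_i\le m')+n\beta(g).
$$
For large $C_3$, there are thus $O(\ell)$ completions except with probability $n^{-10}$. In that case $[1,m']$ splits into $O(\ell)$ intervals, each of which is either not heavy or has length at most $g+1$. By (17),
$$
\mathbb P(|K_{m'}|>C\ell^2)\le2n^{-10}.
$$

Finally, split $n$ into $q=\lceil n/m\rceil\le1+ns$ lengths, each at most $m$. Apply Lemma 4.2(b) with $p=\ell$. By Markov's inequality, the coupling error is at most $C\ell^{3/2}\sqrt q$ except with probability $n^{-2}$. Truncate the independent summands at $C\ell^2$; this changes each mean by $O(n^{-9})$. Hoeffding's inequality then bounds their sum by $C\ell^{5/2}\sqrt q$ except with probability $O(n^{-2})$. ∎

**Lemma 5.2.** *For almost every nontrivial $D$, and for either choice of sign, the numbers $\kappa_k=\kappa(\lambda\pm2^{-k})$ satisfy*
$$
4^i\kappa_i\le Ck^34^k\kappa_k,\qquad k_0\le i\le k. \tag{18}
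$$

*Proof.* Let $\Lambda(u)$ be minus the right derivative of $R$ on $(D_0,1)$. It is nonincreasing. We treat the plus sign; for the minus sign, exchange left and right. At a point $D$ of differentiability, the definition of $L$ gives
$$
\kappa(\lambda+\delta)=\int_{D_0}^D\big(\lambda+\delta-\Lambda(u)\big)_+\,du .
$$
Let $v_k(D)$ be the length of $\{u\in(D_0,D):\Lambda(u)\le\Lambda(D)+2^{-k}\}$. Then
$$
2^{-k-1}v_{k+1}\le\kappa_k\le2^{-k}v_k. \tag{19}
$$

For $1\le i\le k$, let $E_{i,k}=\{D:2^kv_k(D)<k^{-3}2^iv_i(D)\}$. Consider a dyadic interval $I$ of length $2^{-k}$, its ancestor $I^*$ of length $2^{-i}$, and the concentric triple $3I^*$. If $D$ lies in the interval $\Lambda^{-1}(I)$, then $v_k(D)$ is at least the distance from $D$ to the left end of that interval. Also $v_i(D)\le|\Lambda^{-1}(3I^*)|$. Hence
$$
|E_{i,k}\cap\Lambda^{-1}(I)|\le k^{-3}2^{i-k}|\Lambda^{-1}(3I^*)| .
$$
Summing over $I$ gives $|E_{i,k}|\le3k^{-3}$.

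By the Borel–Cantelli lemma, almost every $D$ lies in only finitely many $E_{i,k}$. With (19), this proves (18) for large $k$. The remaining cases are absorbed into $C$, since every $\kappa_k$ is positive. ∎

**Lemma 5.3.** *If $V=V_\lambda>0$, then*
$$
\sup_x\big|\mathbb P(\overline{J_n^\lambda}\le x)-\Phi(x/\sqrt{nV})\big|\le C\ell^3/\sqrt n .
$$

*Proof.* Let $\varphi_m$ and $\sigma_m^2$ be the characteristic function and variance of $\overline{J_m^\lambda}$, and put $\psi_m(t)=e^{-mVt^2/2}$. Lemma 4.2(c) gives $|\sigma_m^2-mV|\le C\sqrt m$. Lemma 4.2(b) with unit blocks, together with (8), gives $\|\overline{J_m^\lambda}\|_4\le C\sqrt m$. We claim that, for a small constant $c_1>0$,
$$
u_m:=|\varphi_m(t)-\psi_m(t)|\le C|t|\ell,\qquad m\le n,\quad |t|\le c_1/\ell. \tag{20}
$$
Below, $a=\lfloor m/2\rfloor$ and $b=m-a$.

First suppose that $mt^2\le c_2$, with $c_2$ small. The function $e^{itx}-1-itx+t^2x^2/2$ has derivative at most $|t|^3x^2/2$ in modulus. Apply it to the two coupled variables of Lemma 4.1, after centering, and use the Cauchy–Schwarz inequality. This gives
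$$
\varphi_m-\varphi_a\varphi_b=-\tfrac12t^2(\sigma_m^2-\sigma_a^2-\sigma_b^2)+O(|t|^3m).
$$
The first term on the right is $O(t^2\sqrt m)$, and all three characteristic functions are $1+O(t^2m)$. Consequently $w_m=\log\varphi_m+t^2\sigma_m^2/2$ satisfies
$$
|w_m-w_a-w_b|\le C|t|^3m,\qquad |w_1|\le C|t|^3 .
$$
It follows that $|w_m|\le C|t|^3m\ell\le C|t|\ell$. Also $t^2|\sigma_m^2-mV|\le C|t|$, so (20) holds in this range.

For larger $m$, the bound $|\varphi_m-\varphi_a\varphi_b|\le C|t|$ from (7) yields
$$
u_m\le(\psi_a+\psi_b+u_a)\max(u_a,u_b)+C|t| .
$$
After a bounded number of doublings beyond $c_2/t^2$, we have $\psi_a,\psi_b\le1/8$. These doublings change only the constant in (20). Choose $c_1$ so that the resulting bound is at most $1/10$. From then on the factor in parentheses is below $1/2$, and (20) follows by induction.

Now split $n$ into $q=\lceil\ell\rceil$ nearly equal lengths, and let $\Sigma$ be the independent sum in Lemma 4.2(b). Put $u=C|t|\ell\le1/10$ and $\psi=\psi_{\lfloor n/q\rfloor}(t)$. By (20),
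$$
|\mathbb Ee^{it\Sigma}-\psi_n(t)|/|t|\le C\ell^2(\psi+u)^{q-1}.
$$
Where $\psi\ge1/10$, we have $|t|\le C\sqrt{q/n}$ and $(\psi+u)^{q-1}\le2$. Elsewhere, $(\psi+u)^{q-1}\le5/n$. Esseen's smoothing inequality [23, Sec. XVI.3] therefore bounds the Kolmogorov distance between $\Sigma$ and $N(0,nV)$ by
$$
C\int_{|t|\le c_1/\ell}\frac{|\mathbb Ee^{it\Sigma}-\psi_n(t)|}{|t|}\,dt+\frac{C\ell}{\sqrt n}\le\frac{C\ell^3}{\sqrt n}.
$$
Finally, Lemma 4.2(b) with $p=\ell$ gives $|\overline{J_n^\lambda}-\Sigma|\le C\ell^2$ except with probability $1/n$. ∎

*Proof of Theorem 3.3.* Let $D$ be a point of differentiability at which (18) holds. For either sign, put $\Delta_k=H^{\lambda\pm2^{-k}}-H^\lambda$. Then $K^{(i)}=2\Delta_i-\Delta_{i-1}$ is a second difference, with $s=\kappa_{i-1}-2\kappa_i\le\kappa_{i-1}$. Moreover,
$$
\overline\Delta_k=2^{k_0-k}\overline\Delta_{k_0}+\sum_{i=k_0+1}^k2^{i-k-1}\overline{K^{(i)}} .
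$$
By Lemma 4.2(b) with unit blocks and (8), $|\overline\Delta_{k_0}|\le C\ell^{3/2}\sqrt n$ except with probability $n^{-2}$. Apply Lemma 5.1 to the other terms, and use (18) and $\kappa_{k_0}>0$. With probability $1-O(1/n)$, we obtain for all $k_0\le k\le k_n$
$$
|\overline\Delta_k|\le C\ell^{5/2}+C\ell^5\sqrt{n\kappa_k}.
$$
By (9), $\mathbb E\Delta_k\le-n\kappa_k+C$. Maximizing over the value of $n\kappa_k$ gives $\Gamma_n\le C\ell^{10}$. Lemma 4.4, with $g$ a large multiple of $\ell$, now yields
$$
\mathbb P\big(-\log Q_n(B(X))>H^\lambda+C\ell^{10}\big)=O(1/n). \tag{21}
$$

By (11), (12) and (21), $\log M^*$ lies within $O(\ell^{10})$ of quantiles of $H^\lambda$ at levels $1-\epsilon\pm O(1/n)$. If $V_\lambda>0$, Lemma 5.3 shows that these quantiles equal
$$
nR(D)+\sqrt{nV_\lambda}\,\Phi^{-1}(1-\epsilon)+O(\ell^3).
$$
If $V_\lambda=0$, then $H^\lambda$ has bounded variance by Lemma 4.2(c), and the quantiles equal $nR(D)+O(1)$. ∎

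### C. Universal coding: proof of Corollary 3.4

We use mixtures and waiting times, in the spirit of [1], [14]. Choose a number $k$ of states with probability $2^{-k}$. Choose the initial law and the rows of the transition and emission matrices independently and uniformly. Let $P_\circ$ be the resulting mixture law on $\mathcal X^n$.

Fix a hidden Markov source with block law $P^n$. The parameters that are entrywise at least $1-1/n$ times the true ones have prior mass at least $n^{-C}$. Hence $P^n\le n^CP_\circ$ for large $n$.

Let $Q_\circ$ minimize $\mathbb E_{P_\circ}[-\log Q(B(X))]$. First-order optimality gives $\mathbb E_{P_\circ}[Q(B(X))/Q_\circ(B(X))]\le1$ for every $Q$. Under the true source, therefore,
$$
\mathbb E\big[Q(B(X))/Q_\circ(B(X))\big]\le n^C\qquad\text{for every }Q. \tag{22}
$$

Draw an i.i.d. database from $\widehat Q$, the average of $Q_\circ$ and the uniform law. By a union bound, some database has the property that, for every $x$, its first entry in $B(x)$ has index at most $Cn/\widehat Q(B(x))\le e^{Cn}$. Encoding this index with an Elias code gives
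$$
\mathsf l_n\le-\log\widehat Q(B(X))+C\ell\le-\log Q_\circ(B(X))+C\ell .
$$
Combine this with (22), Lemma 4.4 and (13), and let $k_0\to\infty$. We find that $(\mathsf l_n-H^\lambda)_+/\sqrt n\to0$ in probability.

Conversely, Kraft's inequality and (3) give $\mathbb E\exp\{H^\lambda-\mathsf l_n'\}\le2$ for every $D$-semifaithful code. This proves assertions 1 and 2. By Jensen's inequality it also gives $\mathbb E\,\mathsf l_n\ge nR(D)-C$.

For the upper bound on the mean, let $Q$ be the average of $Q_n$ and the uniform law. Then $-\log Q(B(X))\le Cn$ always. So (21) gives $\mathbb E[-\log Q(B(X))]\le nR(D)+C\ell^{10}$. Apply Jensen's inequality to (22). ∎

## VI. Examples

### A. Memoryless sources

If $Q$ minimizes $F_1(\lambda)$, then $Q^{\otimes n}$ satisfies (3) with constant $1$. Thus $J_n^\lambda$ is an i.i.d. sum, and $V(D)=\operatorname{Var}j_1^\lambda(X_1)$, in agreement with [2]–[4].

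### B. The binary symmetric Markov source

Let $X_i\in\{-1,1\}$ change sign with probability $\alpha\in(0,1/2)$, and use Hamming distortion. Every $D\in(0,1/2)$ is nontrivial, so (1) holds on this whole interval.

Below Gray's critical level [8], each block is the output of a binary symmetric channel with crossover probability $D$. Taking the input law as $Q_n^\lambda$ gives $J_n^\lambda=-\log P^n(X)+n\log(1-D)$. Hence in that range
$$
V(D)=\alpha(1-\alpha)\log^2\frac{1-\alpha}\alpha .
$$
We now show that the second-order term is present above the critical level as well: *$V(D)>0$ for all $D\in(0,1/2)$.*

Let $Q$ minimize $F_m(\lambda)$. By convexity, we may take it invariant under a global sign change. For $y$ in its support, the expectation in (3) equals $1$, and it is at most $1$ after $y_i$ is flipped. Thus $p=\mathbb P(X_i=y_i|Y=y)$ satisfies $pe^{-\lambda}+(1-p)e^\lambda\le1$. It follows that $\mathbb EX_iY_i\ge\tanh(\lambda/2)$.

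Put $\theta=(1-2\alpha)\tanh^2(\lambda/2)$. On blocks of length $2m$, use the law
$$
Q(y')Q(y'')\big(1+\tfrac\theta2y_m'y_1''\big).
$$
Its $Z$-function is $Z_Q^\lambda(x')Z_Q^\lambda(x'')(1+\frac\theta2u(x')v(x''))$, where $u(x')$ and $v(x'')$ are the means of $y_m'$ and $y_1''$ under $W_m^\lambda$. The functions $u,v$ are odd, and
$$
P^{2m}(x',x'')=P^m(x')P^m(x'')\big(1+(1-2\alpha)x_m'x_1''\big).
$$
Hence $\mathbb E[uv]\ge\theta$. Using $\log(1+t)\ge t-t^2$ for $|t|\le1/2$, we obtain $F_{2m}\le2F_m-\theta^2/4$. Therefore
$$
F_m(\lambda)\ge mL(\lambda)+\theta^2/8\qquad\text{for every }m .
$$

Now restart the chain from a uniform sign at each step, independently with probability $n^{-1/2}$. The new source has flip probability $\alpha+O(n^{-1/2})$, so its $n$-block law has bounded $\chi^2$-divergence from $P^n$. The functional $F_n$ is concave in the source law and additive over independent blocks. Conditioning on the restart times shows that its value for the new source is at least $nL(\lambda)+c\sqrt n$, with $c>0$.

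On the other hand, that value is at most the mean of $j_n^\lambda$ under the new source. By the Cauchy–Schwarz inequality, this mean is at most $nL(\lambda)+C+C\|\overline{J_n^\lambda}\|_2$. Hence $V_\lambda>0$.

### C. Non-Gaussian autoregressive sources

A stable autoregression satisfies Condition 2 if its i.i.d. innovations have a density and finite variance [24]. Theorems 3.1 and 3.3 then apply with any bounded distortion, for example $\min\{1,(x-y)^2\}$.

## VII. Conclusions and Future Directions

The Gaussian approximation (1) holds for every finite-state irreducible aperiodic Markov or hidden Markov source, at every nontrivial distortion level. For general sources with $\beta(k)=O(k^{-r})$, $r>1$, it holds outside a countable set of levels. Three questions are not settled here.

- The remainder in Theorem 3.3 is larger than the $O(\log n)$ known for memoryless sources, and it is proved only for almost every $D$. We do not know whether $O(\log n)$ holds at every nontrivial level for Markov sources.
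- We do not know whether Condition 1 alone rules out corners of $R$ at nontrivial levels.
- Boundedness of the distortion supplies the Lipschitz property in Lemma 4.1. Squared error on unbounded alphabets would require a substitute for it.

## Appendix: Properties of Lagrange-Optimal Reproduction Distributions

The following inequalities are approximate forms of Csiszár's optimality conditions [15]. Their use for comparing individual realizations goes back to Bell and Cover [16] and, in lossy coding, to Kontoyiannis [4].

**Lemma A.1.** *Some $Q$ satisfies (3). A minimizer in $F_n(\mu)$ satisfies it with $1$ in place of $2$, with equality for $Q$-almost every $y$.*

*Proof.* Put $t=e^{-\mu n}/4$, and choose $Q$ with $\mathbb E[-\log Z_Q^\mu]\le F_n(\mu)+t/4$. For a fixed $y$, let
$$
u=e^{-\mu\rho(X,y)}/Z_Q^\mu(X)\in[0,e^{\mu n}].
$$
Comparison with $(1-t)Q+t\delta_y$ gives $\mathbb E\log(1+t(u-1))\le t/4$. Since $|t(u-1)|\le1/4$, we have $\log(1+t(u-1))\ge t(u-1)-t^2(u-1)^2$. Therefore
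$$
\mathbb Eu-1\le\tfrac14+t\,\mathbb E(u-1)^2\le\tfrac12+\tfrac14\mathbb Eu,
$$
and so $\mathbb Eu\le2$.

For a minimizer, differentiating the same comparison at $t=0$ gives $\mathbb Eu\le1$. The $Q$-average of $\mathbb Eu$ over $y$ equals $1$, so equality holds almost everywhere. ∎

**Lemma A.2.** *Inequality (3) implies (4)–(6).*

*Proof.* Integrating (3) against $Q$ gives the first part of (4), and Jensen's inequality gives the second. For (5), take $Q=Q_n^\nu$ in (4) and use $Z_Q^\nu\le e^{n|\mu-\nu|}Z_Q^\mu$.

For (6), take $Q=Q_n^{\theta\mu+(1-\theta)\nu}$. By Hölder's inequality, the exponential in (6) is at most
$$
\big(e^{J_n^\mu}Z_Q^\mu\big)^\theta\big(e^{J_n^\nu}Z_Q^\nu\big)^{1-\theta}.
$$
A second application of Hölder's inequality, together with (4), bounds its mean by $2$. ∎
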